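\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\PP}{{\cal P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title{The maximum of the free energy of the coupled system and chaos in the mixed $p$-spin models.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider two mixed $p$-spin systems with the same Gaussian disorder and with arbitrary coefficients and external fields, coupled by fixing their overlap at $u$. We show that the limiting free energy $\PP(u)$ exists without any convexity assumption. Unless the two systems coincide up to a global spin flip, we prove that $\PP(u)$ equals the sum of their free energies at one explicit point $u_f$ and is strictly smaller everywhere else. In particular, all mixed $p$-spin models, including the Sherrington-Kirkpatrick model in an external field, are chaotic in temperature and in the external field, and deviations of the overlap from $u_f$ are exponentially unlikely.
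\end{abstract}

\section{Introduction and main results.}

We study two spin systems that are built from the same disorder and are coupled through their overlap. Under a convexity assumption, Panchenko \cite{P05} proved that the free energy of such a pair has a limit $\PP(u)$ and characterized it by a variational principle of Aizenman-Sims-Starr type \cite{ASS}. The motivation, due to Talagrand, was that a good understanding of $\PP(u)$ should solve the chaos problem. Here we remove the convexity assumption from the existence theorem and, as our main result, prove that $\PP(u)$ has a unique point of maximum. We first set up the notation.

Let $\Sigma_N=\{-1,+1\}^N$ and write $R(x,y)=N^{-1}\sum_{i\leq N}x_iy_i$ for $x,y\in\Reals^N$. Given one array $g=(g_{i_1,\ldots,i_p})$ of independent standard Gaussian couplings, we consider for $j=1,2$ the Hamiltonians
\begin{equation}
H_N^j(\sigma)=\sum_{p\geq1}\frac{a_p^j}{N^{(p-1)/2}}\sum_{i_1,\ldots,i_p\leq N}g_{i_1,\ldots,i_p}\sigma_{i_1}\cdots\sigma_{i_p}.
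\label{Ham}
\end{equation}
The real coefficients $a_p^j$ may have any signs. We assume that $\sum_p2^p(a_p^j)^2<\infty$ and that each system has a nonzero coefficient with $p\geq2$. If
$$
\xi_{j,j'}(x)=\sum_{p\geq1}a_p^ja_p^{j'}x^p,\qquad
\theta_{j,j'}(x)=x\xi_{j,j'}'(x)-\xi_{j,j'}(x),
$$
then $\e H_N^j(\sigma)H_N^{j'}(\rho)=N\xi_{j,j'}(R(\sigma,\rho))$. We abbreviate $\xi_j=\xi_{j,j}$. Given $h_1,h_2\in\Reals$, let $G^j$ be the Gibbs measure on $\Sigma_N$ proportional to $\exp(H_N^j(\sigma)+h_j\sum_i\sigma_i)$, and let $Z_N^j$ be its partition function. For nonempty $S\subseteq\Sigma_N^2$ we set
$$
Z_N(S)=\sum_{(\sigma,\rho)\in S}\exp\Bigl(H_N^1(\sigma)+H_N^2(\rho)+\sum_{i\leq N}(h_1\sigma_i+h_2\rho_i)\Bigr)
$$
and $F_N(S)=N^{-1}\e\log Z_N(S)$. If $u$ belongs to the set $U_N=\{-1+2i/N:0\leq i\leq N\}$ of possible overlaps, $F_N(u)$ stands for $F_N(\{R(\sigma,\rho)=u\})$.

\begin{theorem}\label{Th1}
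There is a continuous function $\PP$ on $[-1,1]$ such that $F_N(u_N)\to\PP(u)$ whenever $u_N\in U_N$ and $u_N\to u$.
\end{theorem}

When all $\xi_{j,j'}$ are convex this is Theorem 1 in \cite{P05}, and for even models a Parisi formula for the limit was proved in \cite{Pvec}. The general case is a short consequence of the following recent result on non-convex vector spin glasses (a special case of Theorem 1.1 in \cite{Ho}; see also \cite{CHI}).

\begin{proposition}\label{Prop1}(Ho)
Let $P$ be a compactly supported probability measure on $\Reals^D$ and let $\Xi$ be a polynomial on $\Reals^{D\times D}$ with $\Xi(0)=0$. If $H_n$ are centered Gaussian processes on $\Reals^{D\times n}$ with covariance $n\Xi(xy^T/n)$, then
$$
\frac1n\e\log\int\exp\Bigl(H_n(x)-\frac n2\Xi(xx^T/n)\Bigr)dP^{\otimes n}(x)
$$
converges as $n\to\infty$.
\end{proposition}

To state the main result we recall the Parisi formula. For a probability measure $\zeta$ on $[0,1]$, let $\Phi_{j,\zeta}(s,x)$ solve
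$$
\partial_s\Phi=-\frac{\xi_j''(s)}2\Bigl(\partial_x^2\Phi+\zeta([0,s])(\partial_x\Phi)^2\Bigr),\qquad\Phi(1,x)=\log(2\cosh x),
$$
and, with $z$ standard Gaussian, let
$$
\PP_j(\zeta)=\e\Phi_{j,\zeta}(0,h_j+a_1^jz)-\frac12\int_0^1s\xi_j''(s)\zeta([0,s])\,ds.
$$
We will use three known facts. The last two are usually stated for $a_1^j=0$, but the linear term only averages over a Gaussian shift of $h_j$ and does not affect the proofs.

(a) $N^{-1}\e\log Z_N^j\to\PP_j:=\min_\zeta\PP_j(\zeta)$, see \cite{T06,P14}.

(b) $\Phi_{j,\zeta}$ is even and smooth in $x$, with $|\partial_x\Phi|\leq1$ and $0<\partial_x^2\Phi\leq1$. It is continuous in $\zeta$, uniformly in $(s,x)$, and $(\zeta,x)\mapsto\Phi_{j,\zeta}(0,x)$ is strictly convex, see \cite{AC}. In particular, $\PP_j(\zeta)$ has a unique minimizer $\mu_j$. We write $\Phi_j=\Phi_{j,\mu_j}$.

(c) Let $c_j$ be the smallest point of the support of $\mu_j$ and let $z_j$ be centered Gaussian with variance $\xi_j'(c_j)$. If $c_j>0$ then, by the optimality conditions for $\mu_j$ (see \cite{Chen17}),
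\begin{equation}
\xi_j''(c_j)\,\e\bigl(\partial_x^2\Phi_j(c_j,h_j+z_j)\bigr)^2\leq1.
\label{replicon}
\end{equation}

Let $c=\sqrt{c_1c_2}$. For $|u|\leq c$ we take $(z_1,z_2)$ jointly Gaussian with $\e z_1z_2=\xi_{1,2}'(u)$, which is possible by the Cauchy-Schwarz inequality, and define
\begin{equation}
\varphi(u)=\e\,\partial_x\Phi_1(c_1,h_1+z_1)\,\partial_x\Phi_2(c_2,h_2+z_2).
\label{varphi}
\end{equation}
We say that the two systems are {\it distinct} if there is no $e\in\{-1,+1\}$ such that
\begin{equation}
h_2=eh_1\quad\mbox{and}\quad a_p^2=e^pa_p^1\ \mbox{ for all }p\geq1.
\label{same}
\end{equation}

\begin{theorem}\label{Th2}
Suppose that the two systems are distinct. Then the equation $\varphi(u)=u$ has a unique solution $u_f\in[-c,c]$, and
\begin{equation}
\PP(u_f)=\PP_1+\PP_2,\qquad\PP(u)<\PP_1+\PP_2\ \mbox{ for all }u\neq u_f.
\label{main}
\end{equation}
For every $\eps>0$ there is $K$ such that for all $N\geq1$,
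\begin{equation}
\e\,(G^1\otimes G^2)\bigl(|R(\sigma,\rho)-u_f|\geq\eps\bigr)\leq Ke^{-N/K}.
\label{chaos}
\end{equation}
\end{theorem}

The systems are distinct if $a_p^j=\beta_ja_p$ with different $\beta_1,\beta_2>0$, which is chaos in temperature, and also if $|h_1|\neq|h_2|$, which is chaos in the external field. If $h_j=a_1^j=0$ for one of the systems then $\varphi(0)=0$, so $u_f=0$. The assumption cannot be dropped: for two copies of the same even model the law of $|R|$ converges to the Parisi measure \cite{AL}, which need not be a point mass.

The inequality in (\ref{main}) was predicted for the Sherrington-Kirkpatrick (SK) model by Rizzo and Crisanti \cite{RC}. Talagrand proposed to derive it from an upper bound on $\PP(u)$, see Section 15.7 in \cite{T11}. Chaos in disorder was proved by Chatterjee \cite{Chat} and W.-K. Chen \cite{Chen13}, and the equation for $u_f$ comes from \cite{Chen13,Chen14}. Partial results on chaos in temperature were obtained in \cite{CP,Chen14}. Panchenko \cite{P16} proved concentration of the overlap for generic even models. In \cite{Pvec} he left open both the case of all mixed $p$-spin models and the question whether chaos is visible at the level of the free energy. The closest earlier result is due to Aronow and Lopatto \cite{AL}, who proved chaos in temperature for the SK model without external field and gave a criterion for mixed even models. Theorem \ref{Th2} places no such conditions on the mixtures or on the fields.

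Our proof does not use Talagrand's bound. On the rare sites where a suitable Gaussian field is very large, the spins of a sampled configuration are almost frozen, and the rate of freezing reveals the temperature at which it was sampled. From such sites we construct a direction in the space of couplings that does not affect the energy of the configurations typical for the first system, but does affect those typical for the second. Gaussian integration by parts in this direction gives an identity for the cross overlaps, and a cavity computation turns this identity into the equation $\varphi(u)=u$. Identities for coupled systems obtained by integration by parts go back to \cite{CP}, and large cavity fields were used in \cite{AL} to separate different levels of the overlap.

\section{Proof of Theorem \ref{Th1}.}

We denote by $L$ constants that depend only on $(a_p^j)$ and $h_1,h_2$, and by $K$ constants that may also depend on other fixed parameters, but not on $N$. Two standard facts will be used often. By Gaussian concentration, $\log Z_N(S)$ deviates from its mean by more than $\eps N$ with probability at most $2e^{-\eps^2N/L}$. By Gaussian interpolation, if the covariances of two Gaussian Hamiltonians with the same mean differ uniformly by at most $\delta$, then their expected log-partition functions differ by at most $\delta$.

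The first lemma is Lemma 1 in \cite{P05}, stated for general sets.

\begin{lemma}\label{Lflip}
If every pair $(\sigma,\rho)\in S'$ can be turned into an element of $S$ by flipping at most $\eps N$ coordinates of $\rho$, then $F_N(S')\leq F_N(S)+L\sqrt\eps$.
\end{lemma}
{\bf Proof.} We can assume that $\eps\leq1$. Fix a map $S'\to S$ that performs the flips. It changes the Hamiltonian by a Gaussian variable with variance at most $L\eps N$ and mean at most $L\eps N$ in absolute value. The expected maximum of these changes over at most $4^N$ pairs is at most $LN\sqrt\eps$. Each element of $S$ has at most $\sum_{i\leq\eps N}\binom Ni\leq e^{LN\sqrt\eps}$ preimages. \qed

In particular,
\begin{equation}
|F_N(u)-F_N(u')|\leq L|u-u'|^{1/2}\ \mbox{ for }u,u'\in U_N.
\label{Holder}
\end{equation}
Given $M\geq1$, $v\in U_M$ and $N=nM$, we split the sites into $n$ blocks of size $M$. Let $B_N$ be the set of pairs whose overlap within every block is equal to $v$.

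\begin{lemma}\label{Lblock}
For fixed $M$ and $v$, the sequence $F_{nM}(B_{nM})$ converges and
$$
F_N(B_N)\leq F_N(v)\leq F_N(B_N)+LM^{-1/4}+o(1).
$$
\end{lemma}
{\bf Proof.} Truncating the series (\ref{Ham}) changes $F_N(B_N)$ by an amount that is small uniformly in $N$, so to prove convergence we can assume that the series are finite. We view each block of a pair as one spin in $\Reals^{2M}$ (a device also used in \cite{HBC}). Let $P$ be the law on the pairs in $\Sigma_M^2$ with overlap $v$ that is proportional to $\exp\sum_{i\leq M}(h_1\sigma_i+h_2\rho_i)$. The covariance of $H_N^1+H_N^2$ has the form required in Proposition \ref{Prop1}, and its variance is constant on $B_N$. Hence $F_N(B_N)$ converges.

The first inequality is obvious. For the second, sample a pair from the Gibbs measure restricted to $\{R=v\}$. After averaging over $g$, the vector $(\sigma_i\rho_i)_{i\leq N}$ is exchangeable, so the overlap within each block has mean $v$ and variance at most $1/M$. The expected number of flips needed to reach $B_N$ is then at most $N/(2\sqrt M)$. Therefore, the set $S'\subseteq\{R=v\}$ where at most $N/\sqrt M$ flips are needed has average Gibbs weight at least $1/2$. By concentration $F_N(v)\leq F_N(S')+o(1)$, and Lemma \ref{Lflip} applies. \qed

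Now let $u_N\to u$, choose $v\in U_M$ with $|u-v|\leq1/M$, and let $N'=M\lfloor N/M\rfloor$. If $S\subseteq\Sigma_N^2$ is the set of pairs with overlap $v$ on the first $N'$ sites, a comparison of covariances gives $|NF_N(S)-N'F_{N'}(v)|\leq LM$. By Lemma \ref{Lflip}, $|F_N(S)-F_N(u_N)|\leq LM^{-1/2}+o(1)$. Lemma \ref{Lblock} now shows that the upper and lower limits of $F_N(u_N)$ differ by at most $LM^{-1/4}$. Since $M$ is arbitrary the limit exists. By (\ref{Holder}) it depends only on $u$ and is continuous. This proves Theorem \ref{Th1}.

\section{Proof of Theorem \ref{Th2}: separating the two systems.}

From now on the two systems are distinct. Upper indices of configurations will label replicas. We write $H_N^j(\tau)=g\cdot v_j(\tau)$, where $v_j(\tau)\in\ell^2$ is the vector of coefficients in (\ref{Ham}), so that
\begin{equation}
v_j(\tau)\cdot v_{j'}(\tau')=N\xi_{j,j'}(R(\tau,\tau')).
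\label{vv}
\end{equation}
Fix $k\geq2$ such that $a_k^2\neq0$, and set
\begin{equation}
n=1,\ b=\sigma^1\ \mbox{ if $k$ is odd};\qquad n=2,\ b=\frac{\sigma^1-\sigma^2}2\ \mbox{ if $k$ is even}.
\label{nb}
\end{equation}
Let $\p_j$ be the joint law of $(g,\sigma^1,\ldots,\sigma^n,\tau)$ where, given $g$, the configurations are independent, each $\sigma^\ell$ has law $G^1$, and $\tau$ has law $G^j$. Let $r=R(b,\tau)$. A statement holds {\it with overwhelming probability} if it fails with probability at most $Ke^{-N/K}$. Unless we say otherwise, this refers to both $\p_1$ and $\p_2$.

Let $m=100$. For large $N$, fix disjoint sets of sites $I_0,\ldots,I_{m+1}$ of cardinality $\lfloor N/(m+2)\rfloor$, and let $J_t=I_0\cup\ldots\cup I_t$. A coupling is {\it inside} $J_t$ if all its indices belong to $J_t$. A random vector $w\in\Reals^N$ has {\it level} $t$ if it vanishes outside $J_t$, satisfies $\|w\|_\infty\leq K$, and is a function of $\sigma^1,\ldots,\sigma^n$ and of the couplings inside $J_t$. It is important that $w$ depends neither on $\tau$ nor on $j$. Vectors of level $t$ form a linear space and also have level $t+1$. We will start from the vectors
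$$
b_0=\frac N{|I_0|}b\one_{I_0},\qquad\one_0=\frac N{|I_0|}\one_{I_0},\qquad b_*=\frac N{|I_{m+1}|}b\one_{I_{m+1}},
$$
the first two of which have level $0$. Their overlaps with any configuration lie in $[-1,1]$.

\begin{lemma}\label{Lbase}
The limit $\PP_j$ is differentiable in the external field $h$, and its derivative ${\cal M}(\xi_j,h)$ is odd and strictly increasing in $h$. For every $\eta>0$, with overwhelming probability,
$$
|R(b_0,\tau)-r|\leq\eta,\quad|R(b_*,\tau)-r|\leq\eta,\quad|R(\one_0,\tau)-{\cal M}(\xi_j,h_j)|\leq\eta.
$$
\end{lemma}
{\bf Proof.} By (a) and (b), $\PP_j$ is an even and strictly convex function of $h$. It is also a minimum of functions with second derivative at most $1$, so it is differentiable. Together with Gaussian concentration and the exponential Chebyshev inequality, this shows that $N^{-1}\sum_i\tau_i$ is within $\eta/2$ of ${\cal M}(\xi_j,h_j)$ with overwhelming probability. Under $\p_j$ the pairs $(b_i,\tau_i)$ are exchangeable, and it remains to apply Hoeffding's inequality for sampling without replacement. \qed

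The next lemma is our basic tool. The point is that the constant $C$ does not depend on $y$.

\begin{lemma}\label{Lgate}
There is a constant $C$, depending only on the model, with the following property. Let $p\geq1$, $y\in\Reals$, $1\leq t\leq m$, and let $w_2,\ldots,w_p$ have level $t-1$. Then there is a vector $w$ of level $t$ such that $|R(w,\cdot)|\leq1$ on $\Sigma_N$ and, with overwhelming probability,
\begin{equation}
\tanh(X-C)\leq R(w,\tau)\leq\tanh(X+C),\qquad X=y\,a_p^j\prod_{l=2}^pR(w_l,\tau).
\label{gate}
\end{equation}
\end{lemma}
{\bf Proof.} Let $\hat w_l=w_l/|w_l|$, where $|\cdot|$ is the Euclidean norm. If $w_l=0$, let $\hat w_l$ be a fixed unit vector supported on $I_0$. For $i\in I_t$, consider the orthonormal vectors
$$
f_i=\delta_i\otimes\hat w_2\otimes\cdots\otimes\hat w_p
$$
in the space of couplings of order $p$, where $(\delta_i)$ is the standard basis of $\Reals^N$, and let $Y_i=g\cdot f_i$. We have
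$$
f_i\cdot v_j(\tau)=\kappa\tau_i,\quad\mbox{where}\quad\kappa=a_p^j\prod_{l=2}^p\frac{\hat w_l\cdot\tau}{\sqrt N}.
$$
Notice that $|\kappa|\leq L$ and that $\kappa$ does not depend on the spins in $I_t$. If $y_0=y\prod_l(|w_l|/\sqrt N)$ then $\kappa y_0=X$ and $|y_0|\leq K$. We define
$$
A=\{i\in I_t:Y_i\in[y_0,y_0+1]\},\qquad w=\frac{N\one_A}{\max(|A|,\delta N)},
$$
with $\delta>0$ to be chosen. This vector has level $t$ and $|R(w,\cdot)|\leq1$.

With respect to the product of the Gaussian and counting measures, $\p_j$ has density $\Lambda(g,\tau)=G^j(\tau)\prod_{\ell\leq n}G^1(\sigma^\ell)$. If we set $\|\Delta\|_*=\max_{j',\tau'}|\Delta\cdot v_{j'}(\tau')|$ then, since $n\leq2$,
\begin{equation}
|\log\Lambda(g+\Delta,\tau)-\log\Lambda(g,\tau)|\leq6\|\Delta\|_*.
\label{shift}
\end{equation}
Fix $i\in I_t$. Let ${\cal G}_i$ be generated by $\sigma^1,\ldots,\sigma^n$, the couplings inside $J_{t-1}$, the spins $\tau_{i'}$ for $i'\neq i$, and $Y_{i'}$ for $i'\in I_t\setminus\{i\}$. Since $\|f_i\|_*\leq L$, by (\ref{shift}) the conditional density of $Y_i$ given ${\cal G}_i$ is the standard Gaussian density times the exponential of an $L$-Lipschitz function. Therefore,
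\begin{equation}
\p_j(i\in A\,|\,{\cal G}_i)\geq1/K.
\label{count}
\end{equation}

Next, let $\tau^\pm$ be the configuration $\tau$ with the $i$th spin set to $\pm1$, and let $\Delta=v_j(\tau^+)-v_j(\tau^-)-2\kappa f_i$. By (\ref{vv}), $|\Delta|\leq L$ and $\|\Delta\|_*\leq L$. The vector $\Delta$ is orthogonal to $f_{i'}$ for all $i'\in I_t$, including $i'=i$, and it vanishes on the couplings inside $J_{t-1}$. Also,
$$
\Lambda(g,\tau^+)=\Lambda(g,\tau^-)\exp(2h_j+2\kappa Y_i+g\cdot\Delta).
$$
Let $\e'$ be the Gaussian expectation given the couplings inside $J_{t-1}$ and $(Y_{i'})_{i'\in I_t}$. By the Cameron-Martin formula,
$$
\frac{\p_j(\tau_i=1\,|\,{\cal G}_i,Y_i)}{\p_j(\tau_i=-1\,|\,{\cal G}_i,Y_i)}
=e^{2h_j+2\kappa Y_i+|\Delta|^2/2}\,\frac{\e'\Lambda(g+\Delta,\tau^-)}{\e'\Lambda(g,\tau^-)},
$$
and by (\ref{shift}) this lies between $e^{2\kappa Y_i-L}$ and $e^{2\kappa Y_i+L}$. If $i\in A$ then $|\kappa Y_i-X|\leq L$. Thus, for some $L_0$ depending only on the model, on the event $\{i\in A\}$,
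\begin{equation}
\tanh(X-L_0)\leq\e(\tau_i\,|\,{\cal G}_i,Y_i)\leq\tanh(X+L_0).
\label{odds}
\end{equation}

We now condition on $\sigma^1,\ldots,\sigma^n$, the couplings inside $J_{t-1}$ and the spins of $\tau$ outside $I_t$, which determine $X$. Then we reveal the pairs $(Y_i,\tau_i)$, $i\in I_t$, one at a time. By (\ref{count}), (\ref{odds}) and Azuma's inequality, there is $\delta>0$ such that for every $\eps>0$, with overwhelming probability, $|A|\geq\delta N$ and
$$
|A|\tanh(X-L_0)-\eps N\leq\sum_{i\in A}\tau_i\leq|A|\tanh(X+L_0)+\eps N.
$$
Since $|X|\leq K$, for small $\eps$ this gives (\ref{gate}) with $C=L_0+1$. \qed

By repeated use of Lemma \ref{Lgate} we can construct a vector that recognizes from which system $\tau$ was sampled.

\begin{lemma}\label{Ldetect}
Suppose that $a_k^1\neq0$. For every $\eta>0$ there is a vector $w$ of level $m$ such that $|R(w,\cdot)|\leq1$ on $\Sigma_N$ and, with overwhelming probability, either $|r|<\eta$ or
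$$
|R(w,\tau)-\sgn(r)I(j=2)|\leq\eta.
$$
\end{lemma}
{\bf Proof.} Let $e=\sgn(r)$, call $(j,e)$ the {\it type} of $\tau$, and write $[w]=eR(w,\tau)$. All estimates below hold on the event $\{|r|\geq\eta\}$, outside of an event of exponentially small probability. The symbol $\approx$ allows for an error that can be made as small as we wish by the choice of parameters. In this notation, (\ref{gate}) holds with $[w]$ in place of $R(w,\tau)$ and with
$$
X=y\,a_p^je^p\prod_{l=2}^p[w_l].
$$
We will apply Lemma \ref{Lgate} fewer than $m$ times, each time moving up one level. By Lemma \ref{Lbase}, $[b_0]\geq\eta/2$.

{\it Step 1. Taking signs.} Given a vector $w$ and $\delta>0$, apply Lemma \ref{Lgate} with $p=k$, inputs $w,b_0,\ldots,b_0$ and large $y>0$. Since $a_k^j\neq0$ for both $j$, the resulting vector $w'$ satisfies $[w']\approx\sgn(a_k^je^k)\sgn[w]$ whenever $|[w]|\geq\delta$. Repeating the operation with $w'$ in place of $w$ cancels the first factor. We obtain a vector $S(w)$ such that $|R(S(w),\cdot)|\leq1$ and
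$$
[S(w)]\approx\sgn[w]\quad\mbox{whenever}\quad|[w]|\geq\delta.
$$
In particular, $o=S(b_0)$ satisfies $[o]\approx1$. Each time $o$ appears below, we construct it anew with the accuracy needed there.

{\it Step 2. Separating two types.} Fix $e_1,e_2\in\{-1,+1\}$. We claim that there are a vector $w$ and constants $x\in\Reals$ and $\delta>0$ such that
\begin{equation}
[w]\leq x-2\delta\ \mbox{ for type }(1,e_1),\qquad[w]\geq x+2\delta\ \mbox{ for type }(2,e_2).
\label{sep}
\end{equation}
Let $\alpha_p^j=a_p^je_j^p$. Suppose first that $\alpha_p^1\neq\alpha_p^2$ for some $p\geq1$. Choose $y$ with $y(\alpha_p^2-\alpha_p^1)=2C+4$, and then choose $o$ so accurate that $|y\alpha_p^j([o]^{p-1}-1)|\leq1$ for both $j$. Lemma \ref{Lgate} with inputs $o,\ldots,o$ gives a vector $w$ with $[w]\leq\tanh(y\alpha_p^1+C+1)$ for type $(1,e_1)$ and $[w]\geq\tanh(y\alpha_p^1+C+3)$ for type $(2,e_2)$, as required.

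If $\alpha_p^1=\alpha_p^2$ for all $p$, then $\xi_1=\xi_2$. Since (\ref{same}) fails for the sign $e_1e_2$, we have $e_1h_1\neq e_2h_2$. By Lemma \ref{Lbase}, $[\one_0]\approx{\cal M}(\xi_1,e_jh_j)$ for type $(j,e_j)$, and these two numbers are different. So (\ref{sep}) holds with $w=\one_0$ or $w=-\one_0$.

In both cases $d_{e_1,e_2}=S(w-xo)$ satisfies $[d_{e_1,e_2}]\approx-1$ for type $(1,e_1)$ and $[d_{e_1,e_2}]\approx1$ for type $(2,e_2)$. For the remaining types we only know that $|[d_{e_1,e_2}]|\leq1$.

{\it Step 3. Combining the types.} Let $d_{e_2}=S(d_{+,e_2}+d_{-,e_2}-o)$. Then $[d_{e_2}]\approx1$ for type $(2,e_2)$ and $[d_{e_2}]\approx-1$ for both types $(1,\pm)$. Consequently, $d=S(d_++d_-+o)$ satisfies $[d]\approx1$ if $j=2$ and $[d]\approx-1$ if $j=1$. The vector $(d+o)/2$ has the required properties. \qed

Fix $\eta\in(0,1)$. If $a_k^1\neq0$, let $w$ be the vector from Lemma \ref{Ldetect} and let $\psi(x)=|x|x^{k-2}$. If $a_k^1=0$, let $w=b_0$ and $\psi(x)=x^k$. We define a direction in the space of couplings of order $k$ and a function on $\Sigma_N$ by
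$$
\omega=N^{-(k-1)/2}\,b_*\otimes w\otimes b_0^{\otimes(k-2)},\qquad
\phi(\tau)=R(b_*,\tau)R(w,\tau)R(b_0,\tau)^{k-2}.
$$
Then $|\phi|\leq1$, $|\omega|^2\leq KN$ and $\omega\cdot v_j(\tau)=Na_k^j\phi(\tau)$. The vector $\omega$ is supported on the couplings with first index in $I_{m+1}$, and neither $\omega$ nor $\phi$ depends on these couplings. By Lemmas \ref{Lbase} and \ref{Ldetect}, with overwhelming probability,
\begin{equation}
|a_k^1\phi(\tau)|\leq L_1\eta\ \mbox{ under }\p_1,\qquad|\phi(\tau)-\psi(r)|\leq L_1\eta\ \mbox{ under }\p_2,
\label{phi}
\end{equation}
where $L_1$ does not depend on $\eta$. When $|r|<\eta$, this follows because the factor $R(b_*,\tau)$ is small.

\begin{lemma}\label{Lfree}
Let $T=N^{-1}g\cdot\omega-a_k^1\sum_{\ell\leq n}\phi(\sigma^\ell)$. Then $|T|\leq L\eta$ with overwhelming probability.
\end{lemma}
{\bf Proof.} Let $D(s)=\sum_\tau G^1(\tau)\exp(-sNa_k^1\phi(\tau))$. Replacing $g$ by $g-s\omega$ multiplies $G^1(\sigma)$ by $\exp(-sNa_k^1\phi(\sigma))/D(s)$. We apply the Cameron-Martin formula with this shift to each term of the sum $\sum_{\sigma^1,\ldots,\sigma^n}\e\prod_\ell G^1(\sigma^\ell)=1$ and get, under $\p_1$,
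\begin{equation}
\e\Bigl[\exp\bigl(sNT-s^2|\omega|^2/2\bigr)D(s)^{-n}\Bigr]=1.
\label{CM}
\end{equation}
By (\ref{phi}) and Markov's inequality, for some $K_1$ the event
$$
\Omega=\bigl\{G^1(\tau:|a_k^1\phi(\tau)|>L_1\eta)\leq e^{-N/K_1}\bigr\}
$$
has overwhelming probability. If $|sa_k^1|\leq1/K_1$, then $D(s)\leq2\exp(|s|NL_1\eta)$ on $\Omega$, and (\ref{CM}) gives
$$
\e I_\Omega\exp(sNT)\leq4\exp\bigl(2|s|NL_1\eta+K_2s^2N\bigr).
$$
Taking $s\neq0$ of either sign, so small that also $K_2|s|\leq\eta$, we conclude that the probability of $\Omega\cap\{|T|>(2L_1+2)\eta\}$ is at most $8e^{-|s|\eta N}$. \qed

Let us call a sequence of random probability measures $\nu_N$ on $\Sigma_N^2$, possibly indexed by a subsequence of $N$, {\it admissible} if
$$
\e\max_{\sigma,\rho}\log\frac{\nu_N(\sigma,\rho)}{G^1(\sigma)G^2(\rho)}=o(N).
$$
The maximum is nonnegative, so for each $\eps>0$ we have $\nu_N\leq e^{\eps N}G^1\otimes G^2$ with probability tending to one. Therefore, {\it any statement about $g$ and finitely many replicas that holds with overwhelming probability for replicas from $G^1\otimes G^2$ holds with probability tending to one for replicas from $\nu_N$.}

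For the cavity computation, it is convenient to work with the part $\tilde H_N^j$ of $H_{N+1}^j$ that involves only the first $N$ sites. It is given by (\ref{Ham}) with $a_p^j$ multiplied by $(N/(N+1))^{(p-1)/2}$.

\begin{theorem}\label{Th3}
Let $\nu_N$ be the Gibbs measure on $\Sigma_N^2$ with Hamiltonian $\tilde H_N^1(\sigma)+\tilde H_N^2(\rho)+{\cal E}_N(\sigma,\rho)$, where ${\cal E}_N$ is independent of $g$. Let $\la\cdot\ra$ be the average over independent replicas $(\sigma^\ell,\rho^\ell)$ from $\nu_N$. If $(\nu_N)$ is admissible then, with $n$ and $b$ as in (\ref{nb}),
\begin{equation}
\e\Bigl\la\sum_{\ell\leq n}\psi(R(b,\rho^\ell))-n\psi(R(b,\rho^{n+1}))\Bigr\ra\to0.
\label{identity}
\end{equation}
\end{theorem}
{\bf Proof.} Given the couplings inside $J_m$, the variable $g\cdot\omega$ is one of at most $4^N$ centered Gaussian variables with variance at most $KN$. Hence $\e\la T^2\ra\leq K$, and Lemma \ref{Lfree} and admissibility imply that $\limsup|\e\la T\ra|\leq L\eta$. On the other hand, Gaussian integration by parts in the couplings with first index in $I_{m+1}$ gives
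$$
\frac1N\e\la g\cdot\omega\ra=\Bigl(\frac N{N+1}\Bigr)^{(k-1)/2}\e\Bigl\la\sum_{\ell\leq n}\Theta_\ell-n\Theta_{n+1}\Bigr\ra,
$$
where $\Theta_\ell=a_k^1\phi(\sigma^\ell)+a_k^2\phi(\rho^\ell)$. Consequently,
$$
\e\la T\ra=a_k^2\,\e\Bigl\la\sum_{\ell\leq n}\phi(\rho^\ell)-n\phi(\rho^{n+1})\Bigr\ra-n\,\e\la a_k^1\phi(\sigma^{n+1})\ra+o(1).
$$
By admissibility, we can apply (\ref{phi}) to $\tau=\sigma^{n+1}$ and to $\tau=\rho^\ell$ for all $\ell\leq n+1$. Since $a_k^2\neq0$, the absolute value of the left side of (\ref{identity}) is at most $L\eta+o(1)$, and $\eta$ is arbitrary. \qed

\section{Proof of Theorem \ref{Th2}: the cavity computation.}

This section does not rely on Theorem \ref{Th1}, since all we need is that $\PP(u)=\limsup F_N(u_N)$ is well defined and continuous, which follows from (\ref{Holder}). Let
$$
\PP_*=\PP_1+\PP_2,\qquad{\cal U}=\{u:\PP(u)=\PP_*\}.
$$
The overlap takes $N+1$ values. So, by concentration and (\ref{Holder}), $\max\PP=\PP_*$, the set ${\cal U}$ is compact and nonempty, and for every $\eps>0$,
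\begin{equation}
\e\,(G^1\otimes G^2)\bigl(\mathrm{dist}(R(\sigma,\rho),{\cal U})\geq\eps\bigr)\leq Ke^{-N/K}.
\label{nearU}
\end{equation}
Our goal is to show that ${\cal U}$ consists of one point, the fixed point of $\varphi$. We begin with uniqueness, which is similar to the arguments in \cite{Chen13,Chen14}.

\begin{lemma}\label{Lunique}
The function $\varphi$ has at most one fixed point in $[-c,c]$.
\end{lemma}
{\bf Proof.} We can assume that $c>0$. For $|u|<c$, Gaussian integration by parts gives
$$
\varphi'(u)=\xi_{1,2}''(u)\,\e V_1V_2,\qquad V_j=\partial_x^2\Phi_j(c_j,h_j+z_j).
$$
By the Cauchy-Schwarz inequality, $\xi_{1,2}''(u)^2\leq\xi_1''(c_1)\xi_2''(c_2)$ and $\xi_{1,2}'(u)^2<\xi_1'(c_1)\xi_2'(c_2)$. The last inequality is strict because $|u|<c$ and both systems have terms with $p\geq2$. Thus $(z_1,z_2)$ has a positive density on $\Reals^2$. The functions $\partial_x^2\Phi_j(c_j,\cdot)$ are positive and integrable, hence not constant, so $V_1$ and $V_2$ are not proportional. Therefore $(\e V_1V_2)^2<\e V_1^2\,\e V_2^2$, and (\ref{replicon}) implies that $|\varphi'(u)|<1$. \qed

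For the rest of the proof we fix $u=\max{\cal U}$. We will use the perturbation and the synchronization theorem for vector spins from \cite{Potts,Pvec}. For replicas $(\sigma^\ell,\rho^\ell)$, let
$$
Q^{\ell,\ell'}=\begin{pmatrix}R(\sigma^\ell,\sigma^{\ell'})&R(\sigma^\ell,\rho^{\ell'})\\R(\rho^\ell,\sigma^{\ell'})&R(\rho^\ell,\rho^{\ell'})\end{pmatrix}.
$$
Let $(\Gamma_i)_{i\geq1}$ enumerate all finite products of the functions $Q\mapsto\sum_{j,j'}\gamma_j\gamma_{j'}(Q_{j,j'})^p$ with $p\geq1$ and $\gamma\in\mathbb Q^2$.

\begin{proposition}\label{Prop2}(Panchenko)
Let $(Q^{\ell,\ell'})_{\ell,\ell'\geq1}$ be a bounded, symmetric, positive semidefinite random array of $2\times2$ blocks. Suppose that its law is invariant under permutations of replicas, that its diagonal blocks are constant, and that for all $i\geq1$, $n\geq2$ and bounded continuous $f=f((Q^{\ell,\ell'})_{\ell,\ell'\leq n})$,
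\begin{equation}
n\,\e f\,\Gamma_i(Q^{1,n+1})=\e f\,\e\Gamma_i(Q^{1,2})+\sum_{\ell=2}^n\e f\,\Gamma_i(Q^{1,\ell}).
\label{GG}
\end{equation}
Then for $\ell\neq\ell'$ we have $Q^{\ell,\ell'}=\Psi(\tr Q^{\ell,\ell'})$ a.s., where $\Psi$ is a nonrandom, Lipschitz, nondecreasing function with values in the symmetric positive semidefinite matrices.
\end{proposition}

Powers of the trace are linear combinations of the $\Gamma_i$. So, in this situation, (\ref{GG}) holds with any bounded measurable function in place of $\Gamma_i$.

Let $W_i$ be independent centered Gaussian processes on $\Sigma_N^2$ with covariances $\Gamma_i(Q^{1,2})$, independent of $g$. Choose $\eps_i>0$ with $\sum_i\eps_i^2\|\Gamma_i\|_{C^1}\leq1$, where the norm is taken over matrices with entries in $[-1,1]$. For $\lambda\in[0,1]$ and $x\in[1,2]^{\mathbb N}$, let
$$
{\cal E}_N(\sigma,\rho)=\sum_{i\leq N}(h_1\sigma_i+h_2\rho_i+\lambda\sigma_i\rho_i)+N^{1/3}\sum_{i\geq1}\eps_ix_iW_i(\sigma,\rho).
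$$
Let $A_N(\lambda,x)$ be the expected log-partition function of $H_N^1+H_N^2+{\cal E}_N$. Let $\la\cdot\ra$ correspond to the measure $\nu_N$ of Theorem \ref{Th3} with this ${\cal E}_N$, and let $\la\cdot\ra^+$ correspond to the Gibbs measure of $H_{N+1}^1+H_{N+1}^2+{\cal E}_{N+1}$.

Comparing covariances, we see that the processes $W_i$ change $A_N$ by at most $LN^{2/3}$, that $|A_{N+1}-A_N|\leq L$, and that the expected log-partition function of $\nu_N$ is within $L$ of $A_N$. Let $\e_x$ be the expectation in independent $x_i$ uniform on $[1,2]$. The log-partition function has fluctuations of order at most $\sqrt N$, and each $W_i$ has bounded variance. The usual convexity argument (Section 3.2 in \cite{Pbook}) then gives $\e_x\e\la|W_i-\e\la W_i\ra|\ra\leq KN^{1/4}$. Hence, for each $\lambda$,
\begin{equation}
\e_xD_N\to0,\quad\mbox{where}\quad D_N=\sum_{i\geq1}2^{-i}\min\bigl(1,N^{-1/3}\e\la|W_i-\e\la W_i\ra|\ra\bigr).
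\label{DN}
\end{equation}

\begin{lemma}\label{Lselect}
There are a subsequence of $N$ and parameters $\lambda=\lambda_N\to0$ and $x=x_N$ along which $(\nu_N)$ is admissible, $D_N\to0$,
\begin{equation}
A_{N+1}(\lambda,x)-A_N(\lambda,x)\leq\PP_*+o(1),
\label{increment}
\end{equation}
and $R(\sigma,\rho)\to u$ in probability under both $\e\la\cdot\ra$ and $\e\la\cdot\ra^+$.
\end{lemma}
{\bf Proof.} Fix $\lambda\in(0,1)$ and let $\bar A_N=\e_xA_N(\lambda,x)$ and $\alpha=\limsup\bar A_N/N$. Since $u\in{\cal U}$, we have $\PP_*+\lambda u\leq\alpha\leq\PP_*+\lambda$. There are infinitely many $N$ such that
$$
\bar A_N\geq N(\alpha-\lambda^2)\quad\mbox{and}\quad\bar A_{N+1}-\bar A_N\leq\alpha+\lambda^2.
$$
Indeed, otherwise we could start from a large $N$ satisfying the first inequality and show by induction that all later increments exceed $\alpha+\lambda^2$, contrary to the definition of $\alpha$.

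For such $N$, since the increments are bounded, the set of $x$ with $A_{N+1}-A_N\leq\alpha+2\lambda^2$ has probability at least $\lambda^2/L$. If $N$ is large enough then, by (\ref{DN}), this set contains a point $x$ with $D_N\leq\lambda$, and moreover
$$
A_N(\lambda,x)\geq N(\PP_*+\lambda u-2\lambda^2),\qquad A_N(0,x)\leq N(\PP_*+\lambda^2),\qquad N\lambda^2\geq1.
$$
Convexity of the log-partition functions in $\lambda$ now implies that $\e\la R(\sigma,\rho)\ra$ and $\e\la R(\sigma,\rho)\ra^+$ are at least $u-L\lambda$.

We make this choice for each $\lambda$ in a sequence tending to zero. The expected maximal difference between the Hamiltonians of $\nu_N$ and of $G^1\otimes G^2$ is at most $\lambda N+LN^{5/6}$, so $(\nu_N)$ is admissible. The same is true for the measures on $\Sigma_{N+1}^2$. By (\ref{nearU}), for both measures the probability of $R(\sigma,\rho)>u+\eps$ tends to zero for every $\eps>0$. Together with the lower bounds on the expectations, this proves that $R(\sigma,\rho)\to u$. \qed

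Passing to a further subsequence, we can assume that the array $(Q^{\ell,\ell'})$ converges in law under $\e\la\cdot\ra$. We keep the same notation for the limit. Its diagonal blocks are constant, with entries $1$ on the diagonal and $u$ off the diagonal. Since $D_N\to0$, integrating $\e\la fW_i(\sigma^1,\rho^1)\ra$ and $\e\la W_i\ra$ by parts gives (\ref{GG}) in the limit. By Proposition \ref{Prop2} the blocks are symmetric, and we write
$$
Q^{\ell,\ell'}=\begin{pmatrix}q^1_{\ell,\ell'}&r_{\ell,\ell'}\\r_{\ell,\ell'}&q^2_{\ell,\ell'}\end{pmatrix}.
$$

\begin{lemma}\label{Lcross}
We have $r_{1,2}=u$ a.s.
\end{lemma}
{\bf Proof.} Admissibility and (\ref{nearU}), applied to the pair $(\sigma^1,\rho^2)$, show that $r_{1,2}\leq u$ a.s. If $k$ is odd, then $\psi$ is strictly increasing and (\ref{identity}) reads $\psi(u)=\e\psi(r_{1,2})$, which proves the claim.

If $k$ is even, then $\psi(x)=|x|^d$ for some $d\geq1$, and (\ref{identity}) reads
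$$
\e(u-r_{1,2})^d=\e|r_{1,3}-r_{2,3}|^d.
$$
By (\ref{GG}) with $n=2$, the right side equals $\frac12\e|r-r'|^d$, where $r,r'$ are independent copies of $r_{1,2}$. However, $|r-r'|^d\leq(u-r)^d+(u-r')^d$, with strict inequality when both $r<u$ and $r'<u$. Thus $\p(r_{1,2}<u)=0$. \qed

\begin{lemma}\label{Lcavity}
We have $|u|\leq c$ and $\varphi(u)=u$.
\end{lemma}
{\bf Proof.} Let $\zeta_j$ be the law of $q^j_{1,2}$ and let $c_j'$ be the smallest point of its support. The value of $\Psi$ at the smallest point of the support of $\tr Q^{1,2}$ is a positive semidefinite matrix with diagonal $(c_1',c_2')$ and off-diagonal entry $u$. Hence
\begin{equation}
u^2\leq c_1'c_2'.
\label{ucc}
\end{equation}

Let $z_1(\sigma),z_2(\rho)$ and $y(\sigma,\rho)$ be centered Gaussian processes, independent of $\nu_N$, with covariances
$$
\e z_j(\tau)z_{j'}(\tau')=\xi_{j,j'}'(R(\tau,\tau')),\qquad
\e y(\sigma^1,\rho^1)y(\sigma^2,\rho^2)=\sum_{j,j'}\theta_{j,j'}(Q^{1,2}_{j,j'}).
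$$
For $s\in[-1,1]$ we define
$$
B_N(s)=\e\log\Bigl\la\sum_{e_1,e_2=\pm1}\exp\Bigl(e_1(h_1+z_1(\sigma))+e_2(h_2+z_2(\rho))+se_1e_2\Bigr)\Bigr\ra-\e\log\la\exp y\ra.
$$
Let $A^+(s)$ be defined as $A_{N+1}(\lambda,x)$, but with the single term $\lambda\sigma_{N+1}\rho_{N+1}$ replaced by $s\sigma_{N+1}\rho_{N+1}$. Uniformly in $|R|\leq1$ and $e=\pm1$, each $\xi=\xi_{j,j'}$ satisfies
\begin{align*}
(N+1)\xi\Bigl(\frac{NR+e}{N+1}\Bigr)&=(N+1)\xi\Bigl(\frac{NR}{N+1}\Bigr)+e\xi'(R)+O(N^{-1}),\\
N\xi(R)&=(N+1)\xi\Bigl(\frac{NR}{N+1}\Bigr)+\theta_{j,j'}(R)+O(N^{-1}).
\end{align*}
The covariances of the perturbation terms in ${\cal E}_N$ and ${\cal E}_{N+1}$ differ by $O(N^{-1/3})$. Gaussian interpolation therefore gives, uniformly in $s$, the Aizenman-Sims-Starr representation
\begin{equation}
A^+(s)-A_N(\lambda,x)=B_N(s)+o(1).
\label{ASS}
\end{equation}
By the symmetry between sites, the derivative of $A^+$ at $s=\lambda$ equals $\e\la R(\sigma,\rho)\ra^+$, which tends to $u$.

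We compute the limit of $B_N$ in the standard way (see Sections 1.3, 2.3, 2.4 and 3.5 in \cite{Pbook}, and \cite{Pvec}). The quantity $B_N(s)$ is a continuous functional of the law of the array $(Q^{\ell,\ell'})$. In the limit this array is determined by the traces, which satisfy the Ghirlanda-Guerra identities and can therefore be approximated in law by the overlaps of finite Ruelle probability cascades. Thus $B_N(s)$ converges to a function $B(s)$, which is also the limit of the same functional evaluated on these cascades.

We choose the levels of the cascades in the support of $\tr Q^{1,2}$, starting at its smallest point. By Lemma \ref{Lcross}, the blocks at all levels have off-diagonal entry $u$. Denote their diagonal entries by $c_j'=q_0^j\leq\ldots\leq q_\kappa^j$, set $q_{\kappa+1}^j=1$, and let $0<m_0<\ldots<m_\kappa=1$ be the cumulative weights of the levels. Let $\bar\zeta_j$ be the corresponding discrete approximation of $\zeta_j$.

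On the cascade, the field $z_j$ is the sum of a root term $z_j^0$ and of increments with variances $\xi_j'(q_{l+1}^j)-\xi_j'(q_l^j)$. The root terms have variances $\xi_j'(c_j')$ and covariance $\xi_{1,2}'(u)$. Since the off-diagonal entry never changes, {\it the increments of $z_1$ and $z_2$ are independent}. The first term of the functional equals $\e X_0(h_1+z_1^0,h_2+z_2^0)$, where
$$
X_{\kappa+1}(x_1,x_2)=\log\sum_{e_1,e_2}\exp(e_1x_1+e_2x_2+se_1e_2),\qquad X_l=\frac1{m_l}\log\e_l\exp(m_lX_{l+1}),
$$
and $\e_l$ averages over the shift of $(x_1,x_2)$ by the increments at step $l$. At $s=0$, independence gives by backward induction that
$$
X_l=\sum_{j=1,2}\Phi_{j,\bar\zeta_j}(q_l^j,x_j),\qquad\partial_sX_l=\prod_{j=1,2}\partial_x\Phi_{j,\bar\zeta_j}(q_l^j,x_j).
$$
For the second formula we use that $\partial_sX_{\kappa+1}=\tanh x_1\tanh x_2$, and that the expectation in $\partial_sX_l=\e_l[e^{m_l(X_{l+1}-X_l)}\partial_sX_{l+1}]$ factorizes. In the second term of the functional the contributions of $\theta_{1,2}$ cancel, and this term equals $\frac12\sum_j(\theta_{j,j}(1)-\int\theta_{j,j}\,d\bar\zeta_j)$.

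The function $A^+$ and the cascade functionals all have second derivatives in $s$ between $0$ and $1$, so their derivatives converge along with their values. Passing to the limit, we obtain
$$
B(0)=\PP_1(\zeta_1)+\PP_2(\zeta_2),\qquad u=B'(0)=\e\prod_{j=1,2}\partial_x\Phi_{j,\zeta_j}(c_j',h_j+z_j^0).
$$
By (\ref{increment}) and (\ref{ASS}), $B(0)\leq\PP_1+\PP_2$. The uniqueness of the minimizers then forces $\zeta_j=\mu_j$ and $c_j'=c_j$. So (\ref{ucc}) becomes $|u|\leq c$, and the formula for $B'(0)$ becomes $u=\varphi(u)$. \qed

We have shown that $\max{\cal U}$ is a fixed point of $\varphi$. The change of variables $\rho\to-\rho$ replaces $a_p^2$ by $(-1)^pa_p^2$ and $h_2$ by $-h_2$. It keeps the systems distinct, and it turns ${\cal U}$ into $-{\cal U}$ and $\varphi(x)$ into $-\varphi(-x)$. Hence $\min{\cal U}$ is also a fixed point of $\varphi$, and ${\cal U}=\{u_f\}$ by Lemma \ref{Lunique}. This is (\ref{main}), and (\ref{nearU}) becomes (\ref{chaos}). The proof of Theorem \ref{Th2} is complete.

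Let us finish with two comments. The Ising nature of the spins enters in an essential way through Lemma \ref{Lgate}. Some ingredient of this kind is necessary, because the spherical pure $p$-spin models are not chaotic at low temperature \cite{Subag}. Also, our argument is qualitative. It gives no explicit lower bound on $\PP_1+\PP_2-\PP(u)$, and it does not reach the order $|u|^7(\beta_1-\beta_2)^2$ predicted in \cite{RC} for the SK model.

\end{document}
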